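# ON THE MINIMAL COHOMOLOGY OF SINGULAR MINIMAL MODELS

Claude

*Autonomous unpublished manuscript*

## Introduction

A minimal model is meant to be the smallest member of its birational class, and one would like its topology to show this. Wang [Wa] proved that birational smooth minimal models have equal Betti numbers, and that they minimize $H^2$ among smooth models. He proposed that a birational class should carry a "minimal cohomology", realized by its minimal models, and he suggested intersection cohomology for the singular case. He also recorded a question of Mazur: can the minimal cohomology be extracted from an arbitrary smooth model?

The equality of Betti numbers has since been extended to Hodge numbers [DL] and to integral cohomology [SS]. From dimension three on, however, minimal models are usually singular. Then $p$-adic and motivic integration compute the stringy Hodge numbers, which can be negative [SU]. This paper treats the singular case.

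For polarizable rational Hodge structures, write $V\preceq W$ if $V$ becomes a direct summand of $W$ after a Tate twist of each of its simple summands. This implies $\dim V\le \dim W$, and more precisely $\sum_{p-q=i}h^{p,q}(V)\le \sum_{p-q=i}h^{p,q}(W)$ for every $i$.

**Theorem A.** *Let $X$ be a complex projective variety with isolated canonical singularities and with $K_X$ nef. Then*
$$IH^*(X,\mathbf Q)\preceq H^*(X',\mathbf Q)$$
*for every smooth projective variety $X'$ birational to $X$. In particular $\sum_k\dim IH^k(X)\le\sum_k b_k(X')$.*

No morphism $X'\to X$ is assumed, so the decomposition theorem does not apply. Theorem A is a special case of the next result, which allows any singular locus and gives an answer to Mazur's question. Let $M(X')$ be the generalized kernel of quantum multiplication by the Euler field, at a generic parameter made of Hodge classes of positive degree (Definition 3.3). It is a summand of $H^*(X')$ up to Tate twists, and its definition involves only $X'$.

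**Theorem B.** *The summand $M(X')$ is a birational invariant of non-uniruled smooth projective varieties. Suppose that $X'$ is birational to a projective $n$-fold $X$ with canonical singularities and with $K_X$ nef, and let $d=\dim \operatorname{Sing}X$. Then, up to Tate twists, $M(X')$ contains each of*
$$\bigoplus_k W_kH^k(X_{\rm reg})\qquad\text{and}\qquad \bigoplus_{|k-n|\ge d}IH^k(X).$$
*If $X$ is smooth, then $M(X')=H^*(X)$.*

The hypothesis on the singularities in Theorem A cannot be dropped.

**Theorem C.** *For every $n\ge5$ there are birational projective $n$-folds $X$ and $X'$ with trivial canonical bundles, such that $X'$ is smooth, $X$ is factorial and terminal, $\operatorname{Sing}X$ is a curve, and $\sum_k\dim IH^k(X)>\sum_k b_k(X')$.*

So minimal models minimize intersection cohomology when their singularities are isolated, and can fail to do so as soon as they are singular along a curve. Our comparison falls short of Wang's proposal in two respects: it has rational coefficients, and it holds up to Tate twists rather than degree by degree (cf. 5.3).

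The birational invariance of $M$ is deduced in §3 from Iritani's blow-up formula [Ir]. The idea of using that formula in this way belongs to Katzarkov, Kontsevich, Pantev and Yu [KKPY]. The new ingredient is the vanishing theorem of §2. It says that a cycle which avoids the singularities of $X$ has no Gromov–Witten descendants of high order on a resolution, although the resolution may contain many $K$-negative rational curves. Such cycles therefore give regular singular solutions of the quantum connection, and in §4 these are shown to lie in $M$.

## §1 Minimal Models and Their Hodge Structures

We work over $\mathbf C$. Let $X$ be a projective $n$-fold with canonical singularities and with $K_X$ nef. Choose a projective resolution $\phi\colon Y\to X$ which is an isomorphism over $U=X_{\rm reg}$, such that $F=Y-U$ is a simple normal crossing divisor $F_1+\dots+F_l$. Then
$$K_Y=_{\mathbf Q}\phi^*K_X+\sum a_jF_j,\qquad a_j\ge0. \tag{1.1}$$
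We will use only the following consequence of (1.1).

**Definition 1.2.** A smooth projective simple normal crossing pair $(Y,F)$ is *admissible* if $K_Y\cdot\beta\ge0$ for every effective curve class $\beta$ such that $F_j\cdot\beta\ge0$ for all $j$.

If $(Y,F)$ is admissible then $Y$ is not uniruled, since a free rational curve would violate the condition.

**1.3. Hodge structures up to twist.** In the Tannaka group of polarizable rational Hodge structures, let $G$ be the kernel of the character defined by $\mathbf Q(1)$. It is pro-reductive, and the Hodge structures on which it acts trivially are the sums of Tate twists of $\mathbf Q$. Hence simple Hodge structures remain simple under $G$, and two of them become isomorphic exactly when they differ by a twist. Thus $V\preceq W$ if and only if $V_{\mathbf C}$ embeds in $W_{\mathbf C}$ as a $G$-module.

For a smooth projective variety, the $G$-invariants in cohomology are spanned by the Hodge classes. The cup product, the Poincaré pairing and the Gromov–Witten invariants are $G$-invariant, because they are given by algebraic cycles.

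**1.4. The pure parts of $U$.** Let $A$ be the image of $H^*_c(U)\to H^*(Y)$, and let $B$ be the image of $H^*(Y)\to H^*(U)$. By [De],
$$A^k={\rm Gr}^W_kH^k_c(U),\qquad B^k=W_kH^k(U).$$
By Poincaré duality the kernel of $H^*(Y)\to B$ is $A^\perp$, so $B$ is dual to $A$. Put
$$R=A\cap A^\perp=\ker(A\to B).$$
Both $A$ and $R$ are graded ideals. A polarizable Hodge structure is self-dual up to twist, so $A\cong B$ and $R^\vee\cong R$ as $G$-modules.

**Lemma 1.5.** *If $d=\dim\operatorname{Sing}X\ge0$, then $\bigoplus_{|k-n|\ge d}IH^k(X)$ embeds in $B\oplus R$ as a Hodge structure.*

*Proof.* Along a singular stratum of dimension $e$, the stalks of the intersection complex lie in degrees at most $n-e-1$. So its restriction to $\operatorname{Sing}X$ has no hypercohomology in degrees $\ge n+d$. It follows that $H^k_c(U)\to IH^k(X)$ is surjective for $k\ge n+d$. Dually, $IH^k(X)\to H^k(U)$ is injective for $k\le n-d$.

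These are morphisms of mixed Hodge structures, and $IH^k(X)$ is pure of weight $k$ [Sa]. So $IH^k(X)\subset B^k$ for $k\le n-d$. For $k\ge n+d$ it is a quotient of $A^k$, and $A^k$ embeds in $B^k\oplus R^k$ by semisimplicity. Q.E.D.

## §2 A Vanishing Theorem

Brackets denote genus zero Gromov–Witten invariants.

**Theorem 2.1.** *Let $(Y,F)$ be admissible of dimension $n$. Let $\gamma\in H^*(Y)$ restrict to zero on $F$. Let $\alpha\in H^*(Y)$ be arbitrary, and let $\tau_3,\dots,\tau_m\in H^{\ge2}(Y)$. Then for every curve class $\beta$,*
$$\langle\gamma\psi^a,\alpha,\tau_3,\dots,\tau_m\rangle_\beta=0\qquad\text{whenever } a\ge n.$$

The idea is to cut a stable map at the nodes where it first sinks into $F$. The piece carrying $\gamma$ meets each $F_j$ non-negatively. Its virtual dimension is therefore bounded, whatever happens in the other pieces. We carry this out with cycles on a stack that records only the contact with $F$.

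**2.2. The stack of contacts.** We use rational Chow groups of Artin stacks [Kr], with proper push-forward as in [BS, Appendix B], and virtual pull-backs [Ma]. Virtual pull-backs commute with proper push-forward, with Chern classes and with one another. They are functorial for compatible triples of obstruction theories. All our stacks have affine stabilizers, so they are stratified by quotient stacks, as these results require.

The divisors $F_j$ define a smooth morphism $Y\to\mathcal A=[\mathbf A^l/\mathbf G_m^l]$ with relative tangent bundle $T=T_Y(-\log F)$. Let $\mathfrak M_m$ be the stack of $m$-pointed prestable genus zero maps to $\mathcal A$ which send $x_1$ to the dense point. Its objects are curves $(C,x_1,\dots,x_m)$ with line bundles $L_j$ and sections $s_j$ such that $s_j(x_1)\ne0$.

The last condition rigidifies the $L_j$. So $\mathfrak M_m$ is representable over the smooth stack of prestable curves, with a perfect obstruction theory dual to $\bigoplus_jR\pi_*L_j(-x_1)$. Here $\pi$ denotes the universal curve.

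Let $N\subset\overline M_{0,m}(Y,\beta)$ be the open substack where $x_1$ maps to $U=Y-F$. Composition with $Y\to \mathcal A$ gives $\epsilon\colon N\to\mathfrak M$, where $\mathfrak M\subset\mathfrak M_m$ is an open substack of finite type. The morphism $\epsilon$ has a perfect obstruction theory dual to $R\pi_*f^*T$. The triangle $T\to T_Y\to T_{\mathcal A}$ gives a compatible triple, so
$$[N]^{\rm vir}=\epsilon^![\mathfrak M]^{\rm vir}. \tag{2.3}$$

**Lemma 2.4.** *The Chow group of $\mathfrak M$ is spanned by classes $p_*\eta$, where $p\colon\mathfrak Z\to\mathfrak M$ is proper and representable, $\eta$ is a Chow class on $\mathfrak Z$, and the following hold.*

*(i) The curve over $\mathfrak Z$ is glued from a connected curve $C_0$, the root, and $k\ge 0$ tails attached at sections $y_1,\dots,y_k$ of $C_0$. The root carries $x_1$ and the markings indexed by a subset $I\subset\{2,\dots,m\}$. Each $L_j$ has degree $d_j\ge0$ on $C_0$.*

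*(ii) The morphism $\mathfrak Z\to\mathfrak M_{1+|I|+k}$ defined by the root factors through a representable morphism $\mathfrak Z_0\to\mathfrak M_{1+|I|+k}$. The stack $\mathfrak Z_0$ is smooth, irreducible and of finite type, and*
$$\dim\mathfrak Z_0\le|I|-2+\sum_jd_j. \tag{2.5}$$

*Proof.* By excision and noetherian induction, it suffices to find, for each integral closed substack $Z\subset\mathfrak M$, such a morphism $\mathfrak Z\to Z$ which is finite étale over a dense open substack.

At the generic point of $Z$, call a component of $C$ *good* if no $s_j$ vanishes identically on it. The component containing $x_1$ is good. Let $C_0$ be the largest connected union of good components that contains it, and let $y_1,\dots,y_k$ be the nodes joining $C_0$ to the rest of $C$. Then $d_j\ge0$, and at each $y_i$ some $s_j$ vanishes.

Over a dense open substack of $Z$, the orderings of these nodes form a finite étale cover. Let $Z'$ be the normalization of $Z$ in a connected component of this cover. The relative singular locus of the universal curve is finite over the base, so the $y_i$ extend to nodal sections over $Z'$. Cutting along them gives (i) over $Z'$.

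Let $Z_0$ be the closure of the image of $Z'$ in an open substack of finite type of $\mathfrak M_{1+|I|+k}$. Its generic point lies in the locus where all components are good and each $y_i$ is a zero of a prescribed section $s_j$. Let $\Delta_j$ be the sum of the points $y_i$ assigned to $s_j$.

We bound the dimension of this locus. On a fixed pointed curve there are finitely many choices for the $L_j$. The bundle $L_j(-\Delta_j)$ has non-negative degree on every component. It therefore has no $H^1$, and its sections taking the value $1$ at $x_1$ form a space of dimension $d_j-\deg\Delta_j$. The stack of pointed curves has dimension $|I|+k-2$. So $Z_0$ satisfies the bound (2.5).

Finally, let $\mathfrak Z_0\to Z_0$ be a functorial resolution of singularities [Te], and let $\mathfrak Z$ be the main component of $Z'\times_{Z_0}\mathfrak Z_0$. Q.E.D.

*Proof of Theorem 2.1.* Fix $\mathfrak Z$ and $\eta$ as in Lemma 2.4. We study the class $\epsilon^!\eta$ on $N\times_{\mathfrak M}\mathfrak Z$. This stack is a disjoint union of pieces $N_{\beta_0}$, according to the class $\beta_0$ of the root in $Y$. The class $\beta_0$ is effective or zero, and $F_j\cdot\beta_0=d_j\ge0$. By admissibility, $K_Y\cdot\beta_0\ge0$.

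The root of a stable map, marked also at the $y_i$, is stable. Let $K_0$ be the stack of such stable maps of class $\beta_0$, with $x_1$ mapping to $U$, base changed to $\mathfrak Z_0$. It is a Deligne–Mumford stack of finite type. The projection $\epsilon_0\colon K_0\to\mathfrak Z_0$ has virtual relative dimension
$$\chi(C_0,f^*T)=n-K_Y\cdot\beta_0-\sum_jd_j.$$
By (2.5), the class $v=\epsilon_0^![\mathfrak Z_0]$ satisfies
$$\dim v\le n-2+|I|. \tag{2.6}$$

Restriction to the root defines $\rho\colon N_{\beta_0}\to K_0\times_{\mathfrak Z_0}\mathfrak Z$. Let $C'$ be the union of the tails. The exact sequence
$$0\to f^*T|_{C'}(-\textstyle\sum y_i)\to f^*T\to f^*T|_{C_0}\to0$$
gives $\rho$ a perfect obstruction theory, compatible with those of $\epsilon$ and $\epsilon_0$. So $\epsilon^!\eta=\rho^!\epsilon_0^!\eta$ on $N_{\beta_0}$.

Since $\mathfrak Z_0$ is smooth, its diagonal $\delta$ has a Gysin pull-back, and $\eta=\delta^!(\eta\times[\mathfrak Z_0])$. We commute $\epsilon_0^!$ with $\delta^!$. As $\psi_1$ is pulled back from $K_0$, we obtain
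$$\psi_1^a\cap\epsilon^!\eta=\rho^!\,\delta^!\big(\eta\times(\psi_1^a\cap v)\big). \tag{2.7}$$

The class $\psi_1^a\cap v$ lives on a Deligne–Mumford stack, so it is represented by an actual cycle. By (2.6) this cycle has dimension at most $n-2+|I|-a$, and it is zero if that number is negative. The evaluation maps at the markings in $I$ factor through $K_0$. Hence (2.7) is supported over a closed subset $V\subset Y^I$ with
$$\dim V\le n-2+|I|-a\le|I|-2.$$

Now combine this with (2.3), Lemma 2.4 and excision. The push-forward of $\psi_1^a\cap[\overline M_{0,m}(Y,\beta)]^{\rm vir}$ to $Y^m$ is a sum of cycles of two kinds. Those of the first kind lie in $F\times Y^{m-1}$, where $\gamma$ vanishes. Those of the second kind lie over some $V\subset Y^I$ as above. The insertions indexed by $I$ have total degree at least $2(|I|-1)>2\dim V$, so their product vanishes on $V$. Q.E.D.

## §3 The Minimal Piece

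In this section $X$ is a smooth projective variety of dimension $n$ which is not uniruled. Cohomology has complex coefficients, and $\deg$ is half the cohomological degree.

**3.1. The quantum connection.** We follow [Ir, §2]. Let $T_0=1,T_1,\dots$ be a homogeneous basis of $H^*(X)^G$, and put $\tau=\sum t_iT_i$. Let $\mathcal R_X=\mathbf C[[Q,t]]$, where $Q^\beta$ runs over effective classes modulo torsion. This ring is a domain. Power series rings are completed in the graded sense, with $\deg Q^\beta=c_1\cdot\beta$, $\deg t_i=1-\deg T_i$ and $\deg z=1$.

Let $\star$ be the big quantum product at $\tau$. Put $E=c_1+\sum(1-\deg T_i)t_iT_i$ and $\mu=\deg-n/2$. For a divisor class $\omega$, put $\theta_\omega Q^\beta=(\omega\cdot\beta)Q^\beta$. The quantum connection is
$$\nabla_i=\partial_{t_i}+z^{-1}T_i\star,\qquad\nabla_\omega=\theta_\omega+z^{-1}\omega\star,\qquad\nabla_z=z\partial_z-z^{-1}E\star+\mu.$$
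With dual bases $e_j,e^j$ of $H^*(X)$, its fundamental solution is
$$L\gamma=\gamma+\sum_{\beta,k,j}\frac{Q^\beta}{k!}\Big\langle\frac{\gamma}{-z-\psi},e_j,\underbrace{\tau,\dots,\tau}_{k}\Big\rangle_\beta e^j.$$
It satisfies $L^{-1}1=1+\tau/z+O(z^{-2})$, and
$$\begin{gathered}\nabla_iL\gamma=0,\qquad\nabla_\omega L\gamma=L(z^{-1}\omega\gamma),\qquad\nabla_zL\gamma=L\big((\mu-z^{-1}c_1)\gamma\big),\\ (L(-z)\gamma,L(z)\gamma')=(\gamma,\gamma').\end{gathered} \tag{3.2}$$
The pairing $(s(-z),s'(z))$ is flat. All of this also makes sense when $\tau$ is not $G$-invariant.

No rational curve passes through a very general point of $X$. So the point class satisfies $T\star{\rm pt}=0$ for $\deg T>0$, and $L({\rm pt})=e^{-t_0/z}{\rm pt}$.

**Definition 3.3.** The operator $\kappa_X=E\star-t_0$ is independent of $t_0$ and commutes with $G$. For an irreducible complex representation $V$ of $G$, let $m_V(X)$ be the multiplicity of $0$ as a root of the characteristic polynomial of $\kappa_X$ on ${\rm Hom}_G(V,H^*(X))\otimes\mathcal R_X$. The *minimal piece* of $X$ is the $G$-module
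$$M(X)=\bigoplus_VV^{\oplus m_V(X)}.$$
By construction it embeds in $H^*(X)$.

Let $b\colon\tilde X\to X$ be the blow-up of a smooth connected centre $Z$ of codimension $r\ge2$, with exceptional divisor $D$. Write the Novikov monomial of a class $\beta$ on $\tilde X$ as $Q^{b_*\beta}q^{-D\cdot\beta}$, where $\deg q=r-1$. Write $o(1)$ for terms involving only negative powers of $q$. We need the following part of [Ir, Theorems 1.1 and 5.18].

**Theorem 3.4 (Iritani).** *For a suitable integer $s>0$, there are a homogeneous formal change of variables $\tilde\tau\mapsto(\tau,\varsigma_0,\dots,\varsigma_{r-2})$ over $\mathbf C((q^{-1/s}))[[Q]]$ and an isomorphism*
$$\Psi=(\Psi_X,\Psi_Z)\colon\ {\rm QDM}(\tilde X)\longrightarrow\tau^*{\rm QDM}(X)\oplus\bigoplus_j\varsigma_j^*{\rm QDM}(Z)$$
*of quantum $D$-modules over $\mathbf C[z]((q^{-1/s}))[[Q,\tilde\tau]]$. It commutes with the connections in the directions $\tilde\tau$, $Q$, $q$ and $z$. At $Q=\tilde\tau=0$:*

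*(a) $\tau=o(1)$;*

*(b) the $H^0$-component of $\varsigma_j$ is a nonzero multiple of $q^{1/(r-1)}$, and the Novikov variables of $Z$ vanish;*

*(c) $\Psi_X(b^*\alpha)=\alpha+o(1)$ for all $\alpha\in H^*(X)$.*

From now on $\tilde\tau=\sum\tilde t_i\tilde T_i$ is restricted to $H^*(\tilde X)^G$. The equivariance below is also used in [KKPY]. We include a proof.

**Lemma 3.5.** *The map $\Psi_X$ is $G$-equivariant. The class $\tau(\tilde\tau)$ is $G$-invariant, and its $H^0$-component is $\tilde t_0$.*

*Proof.* Put $\Phi=L_X(\tau)^{-1}\Psi_X$. By (a), it is defined over $\mathbf C[z^{\pm1}]((q^{-1/s}))[[Q,\tilde\tau]]$. Let $\omega$ be ample on $X$. By (3.2),
$$z\partial_{\tilde t_i}\Phi=\Phi\circ(\tilde T_i\star),\qquad z\theta_\omega\Phi+\omega\Phi=\Phi\circ(b^*\omega\star),\qquad zq\partial_q\Phi=-\Phi\circ(D\star). \tag{3.6}$$
At $Q=0$ the operator $b^*\omega\star$ is the cup product, which is nilpotent. So the first two equations determine $\Phi$ recursively from its value at $Q=\tilde\tau=0$.

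For $g\in G(\mathbf C)$, the map $\Phi^g=g^{-1}\Phi g$ also satisfies (3.6). We claim that $\Phi^g=\Phi$, and it is enough to check this at $Q=\tilde\tau=0$.

At this point $E\star$ is a scalar plus a nilpotent operator on each summand in Theorem 3.4. By (a) and (b), the scalar for $X$ differs from the scalars for $Z$. The restriction of $\Psi_Xg$ to $\ker\Psi_X$ commutes with $\nabla_z$, so its lowest coefficient in $z$ intertwines the operators $E\star$. It is therefore zero. Hence $\Phi^g=C\Phi$ for some matrix $C$, and $C$ is independent of $q$ by the third equation of (3.6). Both $\Phi b^*$ and $\Phi^gb^*$ equal $1+o(1)$, by (a) and (c). So $C=1$, which proves the claim.

The claim can be rewritten as
$$L_X(g^{-1}\tau)L_X(\tau)^{-1}=(g^{-1}\Psi_Xg\,b^*)(\Psi_Xb^*)^{-1}.$$
The left side is $1$ plus negative powers of $z$, and the right side has no negative powers of $z$. So both sides equal $1$. This gives $g^{-1}\tau=\tau$, and then $g^{-1}\Psi_Xg=\Psi_X$.

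Finally, apply (3.6) to the point class. At $Q=\tilde\tau=0$, the vector $\Phi({\rm pt})={\rm pt}+o(1)$ is independent of $q$, so it equals ${\rm pt}$. The first two equations then give $\Phi({\rm pt})=e^{\tilde t_0/z}{\rm pt}$. Thus
$$\Psi_X({\rm pt})=e^{(\tilde t_0-t_0(\tau))/z}\,{\rm pt}.$$
The left side has no negative powers of $z$, so $t_0(\tau)=\tilde t_0$. Q.E.D.

**Theorem 3.7.** *Birational non-uniruled smooth projective varieties have isomorphic minimal pieces.*

*Proof.* By weak factorization [AKMW], it suffices to compare $\tilde X$ with $X$. Set $z=0$ in Theorem 3.4. By Lemma 3.5, $\Psi_X$ is a $G$-equivariant surjection which intertwines $\kappa_{\tilde X}$ with $\kappa_X(\tau(\tilde\tau))$. On its kernel $\kappa_{\tilde X}$ is invertible, because this holds at $Q=\tilde\tau=0$ by (b).

So $m_V(\tilde X)$ is the multiplicity of the root $0$ for $\kappa_X(\tau(\tilde\tau))$ on ${\rm Hom}_G(V,H^*(X))$. It remains to show that the substitution $f\mapsto f(Q,\tau(\tilde\tau))$ is injective on $\mathcal R_X$.

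Compatibility with $\nabla_i$ gives $\Psi_X(\tilde T_i)=\partial_{\tilde t_i}\tau\star\Psi_X(1)$ at $z=0$. By (c), the derivative of $\tau$ in the direction $b^*\alpha$ is therefore $\alpha+o(1)$ at $Q=\tilde\tau=0$. Let $\tau^\circ$ be the value of $\tau$ at that point. Then, at $Q=0$, the map $\sigma\mapsto\tau(b^*\sigma)-\tau^\circ$ is an invertible formal change of coordinates on $H^*(X)^G$.

Suppose that a nonzero $f=\sum f_\beta Q^\beta$ is killed by the substitution. Choose $\beta$ of least ample degree with $f_\beta\ne0$. The coefficient of $Q^\beta$ shows that $f_\beta(\tau^\circ+\sigma')=0$ identically in $\sigma'$. By (a) we may set $q^{-1/s}=0$, and we obtain $f_\beta=0$. This is a contradiction. Q.E.D.

## §4 The Proofs of Theorems A, B and C

**Theorem 4.1.** *If $(Y,F)$ is admissible, then $M(Y)$ contains $B\oplus R$ as a $G$-module.*

*Proof.* Set $t_0=0$, and let $\mathbf K$ be the fraction field of $\mathcal R_Y/(t_0)$. Consider $\mathcal H=H^*(Y)\otimes\mathbf K((z))$ with the connection $\nabla_z$, and the lattice $\mathcal L=H^*(Y)\otimes\mathbf K[[z]]$. The operator $z\nabla_z$ preserves $\mathcal L$ and induces $-\kappa_Y$ on $\mathcal L/z\mathcal L$.

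Call a connection *regular* if it has a lattice stable under $\nabla_z$. The operator $(z\nabla_z)^k$ equals $z^k$ times a polynomial in $\nabla_z$, so it maps such a lattice into $z^k$ times itself. Any two lattices are commensurable. Hence, in a regular connection, $z\nabla_z$ is nilpotent modulo $z$ on every lattice that it preserves.

A class $\gamma\in A$ restricts to zero on $F$. By Theorem 2.1, $L\gamma$ is a *polynomial* in $z^{-1}$, with constant term $\gamma$. So $L$ defines a $G$-equivariant injection
$$A\otimes\mathbf K((z))\longrightarrow\mathcal H.$$
Let $\mathcal H_1$ be its image. Since $A$ is a graded ideal, (3.2) shows that $\mathcal H_1$ is a subconnection, isomorphic to $A\otimes\mathbf K((z))$ with the connection $z\partial_z-z^{-1}c_1+\mu$. It is regular, with stable lattice $\bigoplus_kz^{-\lfloor k/2\rfloor}A^k\otimes\mathbf K[[z]]$. The same holds with $R$ in place of $A$.

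Pairing with the sections $L(-z)\gamma$, for $\gamma\in R$, gives a $G$-equivariant horizontal surjection
$$\mathcal H\longrightarrow R^\vee\otimes\mathbf K((z))$$
onto a regular connection. Let $\mathcal H_2$ be its kernel. Because $R\subset A^\perp$, the last identity of (3.2) gives $\mathcal H_1\subset\mathcal H_2$.

Intersect the filtration $0\subset\mathcal H_1\subset\mathcal H_2\subset\mathcal H$ with $\mathcal L$ and reduce modulo $z$. This gives a filtration of $H^*(Y)\otimes\mathbf K$ which is stable under $G$ and $\kappa_Y$. Its first and last graded pieces are isomorphic, as $G$-modules, to $A\otimes\mathbf K$ and $R^\vee\otimes\mathbf K$. By regularity, $\kappa_Y$ is nilpotent on both. So $M(Y)$ contains $A\oplus R^\vee\cong B\oplus R$. Q.E.D.

*Proof of Theorems A and B.* Birational invariance is Theorem 3.7. Take $(Y,F)$ as in §1. It is admissible by (1.1). By Theorems 3.7 and 4.1,
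$$B\oplus R\subset M(Y)\cong M(X')\subset H^*(X')$$
as $G$-modules. The two containments of Theorem B follow from 1.4 and Lemma 1.5. If $X$ is smooth, then $Y=X$ and $B=H^*(X)$, so $M(X')=H^*(X)$. Theorem A is the case $d=0$ together with the smooth case, read through 1.3. Q.E.D.

*Proof of Theorem C.* Put $m=n-2\ge3$. Let $V\subset\mathbf P^{m+1}$ be a smooth hypersurface $\{g=0\}$ of degree $m$, so that $K_V=\mathcal O(-2)$. Let $\bar S\subset\mathbf P^{2m+5}$ be the cone over the Segre image of $\mathbf P^1\times V$ with vertex a line $\ell$. It has dimension $n+1$, and it has two small modifications:
$$\bar X'=\mathbf P_V\big(\mathcal O^2\oplus\mathcal O(-1)^2\big),\qquad\bar X=\{g=0\}\subset\mathbf P_{\mathbf P^1}\big(\mathcal O^2\oplus\mathcal O(-1)^{m+2}\big).$$
Here $\mathbf P$ parametrizes lines, and $g$ is evaluated on the summand $\mathcal O(-1)^{m+2}$. The canonical bundle of $\bar X'$ is the pull-back of $\mathcal O_{\bar S}(-4)$.

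Let $S\subset\bar S$ be a general quartic section, and let $X'$ and $X$ be its preimages. By Bertini and adjunction, $X'$ is smooth and connected with trivial canonical bundle.

The quartic meets $\ell$ transversally in four points. Near each of them, $S$ is analytically the affine cone over $\mathbf P^1\times V$. Over this cone, $X'$ is the total space of $\mathcal O_V(-1)^2$, and $X$ is a bundle over $\mathbf P^1$ whose fibre is the affine cone $C(V)\subset\mathbf A^{m+2}$. Away from the four points, both $X$ and $X'$ are isomorphic to $S$.

Thus $X$ is singular exactly along four copies of $\mathbf P^1$. It is isomorphic to $X'$ in codimension one, so $K_X$ is trivial. It has hypersurface singularities in codimension $m+1\ge4$, so it is locally factorial [Gr, XI 3.14]. The blow-up $Y$ of $X$ along the four curves is also the blow-up of $X'$ along the four copies of $V$. Each exceptional divisor $\mathbf P^1\times V$ has discrepancy $1$, so $X$ is terminal.

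Let $p$ be the dimension of the primitive part of $H^m(V)$. The blow-up formula gives
$$\dim H^*(Y)=\dim H^*(X')+4(p+m+1).$$
Now apply the decomposition theorem [BBD] to $Y\to X$. The stalk of the intersection complex at the vertex of $C(V)$ consists of $H^0(V)$ and the primitive part of $H^m(V)$. The remaining cohomology of the fibre is spanned by the $m$ positive powers of the hyperplane class. These contribute $m$ shifted constant sheaves on each singular curve, so
$$\dim H^*(Y)=\dim IH^*(X)+4\cdot2m.$$
Therefore
$$\dim IH^*(X)-\dim H^*(X')=4(p-m+1).$$
This is positive, since $p=\big((m-1)^{m+2}+(-1)^m(m-1)\big)/m>m-1$ for $m\ge3$. For the cubic threefold the difference is $32$. Q.E.D.

## §5 Further Remarks

The first two remarks concern earlier work, and the last two concern what remains open.

**5.1.** In dimension three, Kollár [Ko1] showed that birational $\mathbf Q$-factorial terminal minimal models have the same intersection cohomology. The behaviour of Betti numbers along the threefold minimal model program is studied in [CT]. Theorem C shows that intersection cohomology can grow under a single flop in higher dimensions, even from a smooth variety. For this reason our proof does not follow the steps of the program. The categorical form of minimality is also delicate, since a $K$-inequality need not give an embedding of derived categories [ZZ].

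**5.2.** In the language of [KKPY], $M(X')$ is the Hodge atom containing the point class. That paper shows that a smooth variety with nef canonical class has a single atom. Together with Iritani's theorem, this is essentially the smooth case of Theorem B. Our contribution is the singular case.

Theorem 2.1 extends the observation, basic to the work of Kollár [Ko2] and Ruan [Ru], that point insertions vanish on a non-uniruled variety. For blow-ups of points there are related vanishing theorems of Gathmann [Ga] and Hu [Hu]. Cutting off the root imitates the logarithmic degeneration formula [ACGS], and the use of maps to $[\mathbf A^1/\mathbf G_m]$ follows [AMW].

**5.3.** The Tate twists enter because Novikov variables of nonzero degree are inverted. We do not know whether, under the hypotheses of Theorem A, $IH^k(X)$ embeds in $H^k(X')$ for each $k$. The method also says nothing about torsion.

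**5.4.** The minimal piece can be strictly larger than $IH^*(X)$. For a singular Kummer surface $X$, it is the cohomology of the K3 resolution. By Theorem C it can also have smaller dimension than $IH^*(X)$. It would be interesting to describe it directly on a singular minimal model. A first question is whether it always contains $\bigoplus_k{\rm Gr}^W_kH^k(X)$. Since ${\rm Gr}^W_kH^k(X)$ embeds in $IH^k(X)$, Theorem B gives this when the singularities are isolated.
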